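\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=20mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dn}{\mathrm d^{\nabla}}
\newcommand{\e}{\mathrm e}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
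\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\cosec}{cosec}
\DeclareMathOperator{\Ima}{Im}

\title[Total curvature under a cosectional curvature bound]
{The total curvature inequality in Cartan--Hadamard manifolds
of nonpositive cosectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the total Gauss--Kronecker curvature of a convex hypersurface
in a Cartan--Hadamard $n$-manifold is at least that of the Euclidean sphere,
in every dimension and with no restriction on size, provided the cosectional
curvature is nonpositive. This hypothesis holds when the sectional curvature
is pointwise $\frac{n-2}{n+1}$-pinched, for conformally flat metrics, and for
arbitrary products of three-manifolds. More generally, we obtain the
Chern--Lashof inequality and its equality case in every codimension.
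The proof shows that the Gauss--Bonnet--Chern integrand is a hyperbolic
polynomial in the Hessian of a function, and uses the resulting equation of
Monge--Amp\`ere type to concentrate the whole integral at finitely many points.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $(M^n,g)$, $n\geq2$, be a smooth Cartan--Hadamard manifold, so that $M$
is complete and simply connected and $\sec_g\leq0$. A convex hypersurface
$\Gamma\subset M$ is the boundary of a compact convex set with interior
points. If $\Gamma$ is smooth, its Gauss--Kronecker curvature $GK$ is the
product of its principal curvatures. Let $s_{n-1}$ be the area of the unit
sphere in $\R^n$. The total curvature problem asks whether
\begin{equation}
 \int_\Gamma GK\geq s_{n-1}.
 \label{eq:TC}
\end{equation}
There is a version in every codimension. For a closed immersed submanifold
$\Sigma$, with unit normal bundle $U\Sigma$ and shape operators $A_\nu$, it
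reads
\begin{equation}
 \tau(\Sigma):=\int_{U\Sigma}|\det A_\nu|\geq2s_{n-1}.
 \label{eq:CL}
\end{equation}
In $\R^n$ this is the theorem of Chern and Lashof \cite{ChernLashof}, whose
proof rests on the Gauss map. Its extension to nonpositive curvature was
proposed by Willmore and Saleemi \cite{WillmoreSaleemi}, and Gromov
\cite[p.~66]{BGS} asked about the hypersurface inequality and its equality
case.

Ghomi and Spruck \cite{GS}, following Kleiner \cite{Kleiner} in dimension
three, showed that \eqref{eq:TC} implies the Cartan--Hadamard isoperimetric
inequality. The latter has since been obtained by other means. Wheeler
\cite{Wheeler} proved it in every dimension under tight pinching with a
slowly varying curvature scale, and Chen, Ghomi and Wang \cite{CGW} proved it
for $n\leq9$. The general case is due to OpenAI \cite{OpenAI}; see also
Agnoletto, Da Silva, Nardulli and Resende \cite{ADNR} and Lytchak
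\cite{Lytchak}. These isoperimetric theorems do not give \eqref{eq:TC}.

For $n\leq3$, \eqref{eq:TC} follows from the Gauss--Bonnet theorem, and Ghomi,
Hoisington, Raffaelli and Stavroulakis \cite{GHRS} have determined the
equality case of \eqref{eq:CL} for surfaces in three-manifolds. In higher
dimensions \eqref{eq:TC} has been proved in hyperbolic space \cite{Borbely},
when the curvature is constant near $\Gamma$ \cite{GhomiStavroulakis}, and
when $M$ has nullity at least $n-3$ \cite{GhomiNullity}. Under the bounds
$-b^2\leq\sec_g\leq-a^2<0$, Ghomi \cite{GhomiPinching} proved it for
hypersurfaces of diameter at most $\delta_na/b^2$. He removed the diameter
restriction when $n=4$ and $a^2/b^2\geq1/\sqrt3$, and when $n=5$ and
$a^2/b^2\geq(1+\sqrt{113})/14$.

Call a compact convex subset of $M$ \emph{flat} if it is isometric to a convex
subset of Euclidean space. We prove the following.

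\begin{theorem}
\label{thm:main}
Let $(M^n,g)$ be a Cartan--Hadamard manifold of nonpositive cosectional
curvature. Every smooth immersion in $M$ of a closed connected manifold
$\Sigma^k$, $1\leq k\leq n-1$, satisfies \eqref{eq:CL}. Equality holds if and
only if $\Sigma$ is embedded as the relative boundary of a flat convex set of
dimension $k+1$.

In particular, every smooth convex hypersurface satisfies \eqref{eq:TC}, with
equality if and only if the body which it bounds is flat.
\end{theorem}

The curvature condition is that of Petrunin \cite{Petrunin}, who introduced it
to study which Riemannian metrics can be approximated by polyhedral metrics
with a one-sided curvature bound. Our sign convention is
$R(v,w,v,w)=\sec_g(v\wedge w)$ for orthonormal $v$ and $w$.

\begin{definition}
\label{def:cosec}
A Riemannian manifold has \emph{nonpositive cosectional curvature}, written
$\cosec_g\leq0$, if at each point $x$ there are finitely many covectors
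$\alpha_j,\beta_j\in T_x^*M$ such that
\begin{equation}
 R_x=-\sum_j(\alpha_j\wedge\beta_j)\otimes(\alpha_j\wedge\beta_j).
 \label{eq:cosec}
\end{equation}
The covectors need not depend continuously on $x$.
\end{definition}

Lemma~\ref{lem:pinching} below verifies this condition under an explicit
pointwise pinching hypothesis.

\begin{corollary}
\label{cor:pinching}
The conclusions of Theorem~\ref{thm:main} hold in every Cartan--Hadamard
manifold for which there is a function $\kappa\colon M\to[0,\infty)$ with
\begin{equation}
 -\kappa(x)\leq\sec_g(\sigma)\leq-\frac{n-2}{n+1}\,\kappa(x)
 \label{eq:pinching}
\end{equation}
for all $x\in M$ and all two-planes $\sigma\subset T_xM$.
\end{corollary}

Some comments on the hypotheses are in order.

\begin{remark}
No bound, regularity or positivity is required of $\kappa$. For $n=4$ and
$n=5$ the constants in \eqref{eq:pinching} are $2/5$ and $1/2$, both below
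those of \cite{GhomiPinching}. The manifolds of controlled variation of
curvature in \cite{Wheeler} are pointwise $(1-\varepsilon_n)$-pinched, where
the explicit $\varepsilon_n$ given there is smaller than $3/(n+1)$ and decays
faster than exponentially in $n$. Corollary~\ref{cor:pinching} therefore
gives \eqref{eq:TC} on all of them, without using the Lipschitz condition on
$\kappa^{-1/2}$.
\end{remark}

\begin{remark}
\label{rem:examples}
Theorem~\ref{thm:main} also covers metrics which are far from pinched. If the
curvature operator has an orthonormal eigenbasis of simple bivectors, then its
eigenvalues are sectional curvatures, and $\cosec_g\leq0$ is equivalent to
$\sec_g\leq0$. This applies when $n\leq3$, when the nullity is at least $n-3$,
and when $g$ is locally conformally flat. Condition \eqref{eq:cosec} is
preserved by Riemannian products. Complex hyperbolic space satisfies it by
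Lemma~\ref{lem:pinching}, since there $\sec_g\leq-1$ and $\Ric=-(n+2)g$. The
theorem thus holds in any product of Cartan--Hadamard manifolds of these kinds
and of those in Corollary~\ref{cor:pinching}.
\end{remark}

\begin{remark}
For $n\geq4$ the condition $\cosec_g\leq0$ is stronger than $\sec_g\leq0$, and
we make no claim about arbitrary Cartan--Hadamard manifolds. The condition
enters only through Proposition~\ref{prop:stable}, which fails under a
sectional curvature bound alone; see Remark~\ref{rem:failure}.
\end{remark}

Let us describe the argument. For a nonempty finite set $X\subset M$ and
$x\in X$, the normal cone of $X$ at $x$ is
\[
 N_x(X)=\{p\in T_xM:\langle p,\log_xx'\rangle\leq0\text{ for all }x'\in X\},
 \qquad \log_x=\exp_x^{-1}.
\]
Its standard Gaussian measure $\gamma(N_x(X))$ is the exterior angle at $x$,
as a fraction of the full sphere. We deduce \eqref{eq:CL} from the discrete
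inequality
\begin{equation}
 \sum_{x\in X}\gamma(N_x(X))\geq1.
 \label{eq:angles}
\end{equation}
In the form given to it by Mathai and Quillen \cite{MathaiQuillen}, the
Gauss--Bonnet--Chern theorem says that
\[
 (2\pi)^{-n/2}\int P(\Hess u)\,\e^{-|\nabla u|^2/2}\dd\Vol_g
\]
is unchanged by compactly supported variations of a function $u$. Its value is
close to one when $u$ is convex and steep near the boundary of a ball. Here
$P(A)$ is $\det A$ plus terms of lower degree, whose coefficients are the
exterior powers of $R$.

The main new observation is that $P$ is hyperbolic in the sense of G\aa rding
when $\cosec_g\leq0$. It therefore has a convex domain of ellipticity, which
consists of positive definite forms and on whose boundary $P$ vanishes. Among
functions whose Hessians lie in this domain we raise $u$ as far as possible,
subject to $u\leq0$ on $X$. In the limit $P(\Hess u)$ vanishes away from $X$,
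apart from a negligible boundary layer. The integral is then carried by the
subdifferentials of $u$ at the points of $X$ where $u=0$. These lie in the
normal cones, and \eqref{eq:angles} follows.

The Gauss--Bonnet--Chern theorem is also the starting point of
\cite{GhomiNullity,GhomiPinching}. There it is applied to the given convex
body, and the terms of higher order in $R$ either vanish or are estimated. Here
the choice of $u$ cancels them exactly, which is why size plays no part. Our
proof of hyperbolicity adapts the method of Heilmann and Lieb
\cite{HeilmannLieb} and of Lieb and Sokal \cite{LiebSokal}; when $A$ and $R$
are both diagonal, $P$ is the matching polynomial studied in
\cite{HeilmannLieb}. The raising of $u$ is a version of Perron's method, as
used for Monge--Amp\`ere operators by Bedford and Taylor \cite{BedfordTaylor}
and for G\aa rding cones by Harvey and Lawson \cite{HarveyLawson}.

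Section~\ref{sec:prelim} sets up the notation and proves the Gauss--Bonnet
identity and the pinching criterion. Hyperbolicity is established in
Section~\ref{sec:hyperbolic}. In Section~\ref{sec:maximiser} we construct the
extremal function and prove \eqref{eq:angles}. Section~\ref{sec:proof} passes
from finite sets to submanifolds and treats equality.

\section{Notation and preliminary identities}
\label{sec:prelim}

We identify vectors and covectors by $g$, and write $\conv(X)$ for the closed
convex hull of $X$. The subdifferential of a geodesically convex function $u$
on a convex set $B$ is
\[
 \partial u(x)=\{p\in T_xM:u(x')\geq u(x)+\langle p,\log_xx'\rangle
 \text{ for all }x'\in B\}.
\]
The Gaussian density on $T_xM$ is $G(p)=(2\pi)^{-n/2}\e^{-|p|^2/2}$. For an
immersed submanifold with second fundamental form $\II$ and a normal vector
$q$, we put $A_q=-\langle\II,q\rangle$. The fibres of $U\Sigma$ carry
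spherical measure, which is counting measure in codimension one. Thus
$\tau(\Gamma)=2\int_\Gamma GK$ for a convex hypersurface.

Let $V$ be an $n$-dimensional Euclidean space with orthonormal coframe
$e^1,\ldots,e^n$. We work in the algebra $\Lambda V^*\otimes\Lambda V^*$ of
double forms, with product
\[
 (\alpha\otimes\beta)(\alpha'\otimes\beta')
 =(\alpha\wedge\alpha')\otimes(\beta\wedge\beta').
\]
Elements of bidegrees $(p,q)$ and $(p',q')$ commute up to the sign
$(-1)^{pp'+qq'}$. In particular, elements of the bidegrees $(p,p)$ commute with
one another. A bilinear form $A$ and an algebraic curvature tensor $R$ are
regarded as the double forms
\[
 \sum_{i,j}A_{ij}\,e^i\otimes e^j,\qquad
 \sum_{i<j,\ k<l}R_{ijkl}\,(e^i\wedge e^j)\otimes(e^k\wedge e^l).
\]
Let $[\,\cdot\,]$ be the coefficient of
$(e^1\wedge\dots\wedge e^n)\otimes(e^1\wedge\dots\wedge e^n)$. The
\emph{Gauss--Bonnet polynomial} of $R$ is
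\begin{equation}
 P_R(A)=[\e^{A+R}]=\sum_{2m\leq n}\frac{[R^mA^{n-2m}]}{m!\,(n-2m)!}.
 \label{eq:P}
\end{equation}
The components of $A^j/j!$ are the $j\times j$ minors of $A$. Hence $P_R(A)$
is a linear combination of minors, the empty minor being $1$, and its part of
degree $n$ is $\det A$. For $n=2$ it is $\det A+\sec$. On $M$ we write
$P_x=P_{R_x}$, or just $P$.

The next lemma is the transgression formula of \cite{MathaiQuillen}. We
include its proof because the signs matter.

\begin{lemma}
\label{lem:GB}
Let $B\subset M$ be a closed geodesic ball. If two smooth functions on $B$
agree near $\partial B$, they give the same value to
\[
 I(u)=\int_BP(\Hess u)\,G(\nabla u)\dd\Vol_g.
\]
\end{lemma}

\begin{proof}
Let $\dn$ be the covariant exterior derivative in the first factor, and let
$\iota$ be contraction with $\nabla u$ in the second. They are antiderivations
for the first and second degree respectively. Put $s=|\nabla u|^2/2$ and
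$A=\Hess u$. Then $\iota A=\dn s$, while the Ricci and second Bianchi
identities give $\dn A=-\iota R$ and $\dn R=0$. Consequently
\[
 (\dn+\iota)(-s+A+R)=0,\qquad\text{and so}\qquad
 (\dn+\iota)E=0,\quad E=\e^{-s+A+R}.
\]
Vary $u$ in the direction of a function $\phi$ which vanishes near
$\partial B$, and put $\eta=1\otimes\mathrm d\phi$. The variation of $E$ is
\[
 (\Hess\phi-\langle\nabla u,\nabla\phi\rangle)E
 =(\dn\eta-\iota\eta)E+\eta(\dn+\iota)E=(\dn-\iota)(\eta E).
\]
The image of $\iota$ has no component of bidegree $(n,n)$. As the volume form
is parallel, the variation of $[E]\dd\Vol_g$ is therefore the differential of
a form which vanishes near $\partial B$. Since $[E]=\e^{-s}P(A)$, Stokes'
theorem shows that $I$ is constant on the segment joining the two functions.
\end{proof}

The pinching criterion comes from an averaging identity, analogous to the one
used by Demailly and Skoda \cite{DemaillySkoda} for Hermitian vector bundles.
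Compare also the pinching estimates for the curvature operator in
\cite{BourguignonKarcher}.

\begin{lemma}
\label{lem:pinching}
Suppose that
\begin{equation}
 (n+2)\sec_g(\xi\wedge z)\leq\Ric(z,z)
 \label{eq:riccipinching}
\end{equation}
for every orthonormal pair $\xi,z$. Then $\cosec_g\leq0$. Moreover,
\eqref{eq:pinching} implies \eqref{eq:riccipinching}.
\end{lemma}

\begin{proof}
Fix $v,w\in T_xM$. Let $\xi$ be a standard Gaussian vector in $T_xM$ and put
$z=\langle\xi,v\rangle w-\langle\xi,w\rangle v$, which is orthogonal to $\xi$.
For any bilinear form $h$ and any vectors $a,b$,
\[
 \mathbb E\,\langle\xi,a\rangle\langle\xi,b\rangle h(\xi,\xi)
 =\langle a,b\rangle\tr h+h(a,b)+h(b,a).
\]
Expanding $z$ and applying this to each term, we find
\begin{align*}
 \mathbb E\,R(\xi,z,\xi,z)
 &=6R(v,w,v,w)+|v|^2\Ric(w,w)+|w|^2\Ric(v,v)-2\langle v,w\rangle\Ric(v,w)\\
 &=6R(v,w,v,w)+\mathbb E\Ric(z,z).
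\end{align*}
The same formula gives
$\mathbb E\,|\xi|^2\Ric(z,z)=(n+2)\,\mathbb E\Ric(z,z)$. Hence
\[
 -6R(v,w,v,w)=\mathbb E\,h_\xi(z,z),\qquad
 h_\xi=\frac{|\xi|^2}{n+2}\Ric-R(\xi,\cdot,\xi,\cdot).
\]
By \eqref{eq:riccipinching}, the restriction of $h_\xi$ to $\xi^\perp$ is
nonnegative, so it is a sum of squares of covectors $\beta_j(\xi)$. Thus
$h_\xi(z,z)=\sum_j(\xi\wedge\beta_j(\xi))(v,w)^2$. An algebraic curvature
tensor is determined by its sectional curvatures, and so $R_x$ is an average
of tensors of the form \eqref{eq:cosec}. These tensors form a closed convex
cone, since they are generated by a compact set on which the scalar curvature
is $-2$. This proves the first assertion.

Under \eqref{eq:pinching} we have
$\Ric(z,z)\geq\sec_g(\xi\wedge z)-(n-2)\kappa\geq(n+2)\sec_g(\xi\wedge z)$.
\end{proof}

\section{Hyperbolicity of the Gauss--Bonnet polynomial}
\label{sec:hyperbolic}

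We extend $P_R$ to complex symmetric forms and locate its zeros.

\begin{proposition}
\label{prop:stable}
If $R$ has the form \eqref{eq:cosec}, then $P_R(Z)\neq0$ for every complex
symmetric form $Z$ with positive definite imaginary part.
\end{proposition}

\begin{proof}
We use induction on the number of terms in \eqref{eq:cosec}. If $R=0$ then
$P_R=\det$, and $Z$ is nondegenerate because $\Ima Z(v,\bar v)>0$ for
$v\neq0$.

Suppose the assertion holds for $R$. Put $a=\alpha\otimes\alpha$ and
$b=\beta\otimes\beta$, so that
\[
 a^2=b^2=0,\qquad ab=(\alpha\wedge\beta)\otimes(\alpha\wedge\beta).
\]
Fix $Z$ with $\Ima Z>0$. There are complex numbers $c_1,c_2,c_3$ with
\[
 h(s,t):=\frac{P_R(Z+sa+tb)}{P_R(Z)}
 =\frac{[\e^{Z+R}(1+sa)(1+tb)]}{P_R(Z)}=1+c_1s+c_2t+c_3st,
\]
and then $P_{R-ab}(Z)=[\e^{Z+R}(1-ab)]=(1-c_3)P_R(Z)$. We must show that
$c_3\neq1$.

The forms $a$ and $b$ are nonnegative, so $h(s,t)\neq0$ whenever
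$\Ima s\geq0$ and $\Ima t\geq0$. It follows that $\Ima c_1\leq0$, for otherwise
$(-1/c_1,0)$ would be such a zero. Likewise $\Ima c_2\leq0$. If $c_3=1$, then
\[
 h(s,t)=(s+c_2)(t+c_1)+1-c_1c_2.
\]
Choose a square root $\zeta$ of $c_1c_2-1$ with $\Ima\zeta\geq0$. Then $h$
vanishes at $(\zeta-c_2,\zeta-c_1)$, both of whose coordinates have nonnegative
imaginary part. This is a contradiction.
\end{proof}

We recall G\aa rding's theorem \cite{Garding}. Let $Q$ be a real homogeneous
polynomial and $e$ a vector with $Q(e)>0$, and suppose that
$t\mapsto Q(y+te)$ has only real zeros for every real $y$. Then
$\{y:Q(y+te)>0\text{ for all }t\geq0\}$ is an open convex cone.

From now on we assume $\cosec_g\leq0$. For $x\in M$ define a set of real
symmetric forms on $T_xM$ by
\begin{equation}
 \cC_x=\{A:P_x(A+tg)>0\text{ for all }t\geq0\}.
 \label{eq:cone}
\end{equation}
A smooth function $u$ is \emph{admissible} if $\Hess u(x)\in\cC_x$ at every
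point of its domain.

\begin{corollary}
\label{cor:cone}
The sets $\cC_x$ have the following properties.
\begin{enumerate}
\item[(i)] Each $\cC_x$ is convex, and $A+A'\in\cC_x$ whenever $A\in\cC_x$ and
$A'\geq0$.
\item[(ii)] If $A\in\cC_x$, then $A$ is positive definite and
$P_x(A+tg)\geq P_x(A)>0$ for $t\geq0$.
\item[(iii)] If $A\in\cC_x$, then $\tr(A|_\sigma)\geq2\sqrt{-\sec_g(\sigma)}$
for every two-plane $\sigma\subset T_xM$.
\item[(iv)] The set $\{(x,A):A\in\cC_x\}$ is open. For $(x,A)$ in a compact
set, $A+tg\in\cC_x$ for all $t$ above a fixed bound.
\end{enumerate}
\end{corollary}

\begin{proof}
The polynomial $Q(A,s)=[\e^{A+s^2R_x}]$ is homogeneous of degree $n$. It equals
$\det A$ for $s=0$ and $s^nP_x(A/s)$ for $s\neq0$. By
Proposition~\ref{prop:stable} and complex conjugation, $t\mapsto Q(A+tg,s)$ has
only real zeros when $A$ and $s$ are real. Let $\widehat\cC$ be the open convex
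cone given by G\aa rding's theorem with $e=(g,0)$. Its slice at $s=1$ is
$\cC_x$, and its slice at $s=0$ is the set of positive definite forms. An open
convex cone is preserved by adding elements of its closure, which gives (i).

Since $Q$ is even in $s$, the cone contains $(A,-1)$ along with $(A,1)$. It
then contains $(A,0)$, so $A>0$. For $A\in\cC_x$ the polynomial
$t\mapsto P_x(A+tg)$ is monic and all its zeros are real and negative. It is
therefore increasing on $[0,\infty)$. This proves (ii), and (iv) follows from
the continuity of the zeros of a monic polynomial.

For (iii), take an orthonormal frame with $\sigma=e_1\wedge e_2$. By (i) and
(ii), $P_x(A+t\sum_{i\geq3}e^i\otimes e^i)$ is positive for $t\geq0$. It has
degree at most $n-2$ in $t$, and the coefficient of $t^{n-2}$ is
$\det(A|_\sigma)+\sec_g(\sigma)$. This coefficient is thus nonnegative, and
(iii) follows from the arithmetic--geometric mean inequality.
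\end{proof}

\begin{remark}
\label{rem:failure}
On $\R^4$ let $\omega=e^1\wedge e^2+e^3\wedge e^4$, and let $R$ be the
algebraic curvature tensor with $R(v,w,v,w)=-\omega(v,w)^2$. Its sectional
curvature is nonpositive, but $P_R(tg)=t^4-2t^2+\frac53$ has no real zero.
\end{remark}

\section{Constrained maximisers and exterior angles}
\label{sec:maximiser}

Fix $o\in M$ and $\rho>0$, and let $B$ be the closed ball of radius $3\rho$
about $o$. The following proposition concentrates the integral of
Lemma~\ref{lem:GB} on a prescribed finite set.

\begin{proposition}
\label{prop:maximiser}
Let $X\subset B_\rho(o)$ be finite and nonempty, and let $\varepsilon>0$. There
are admissible functions $u_j$ on $B$, with $u_j\leq0$ on $X$, which converge
uniformly to a convex function $u$ satisfying
\begin{equation}
 \sum_{x\in X,\ u(x)=0}\gamma(\partial u(x))\geq1-\varepsilon.
 \label{eq:concentration}
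\end{equation}
\end{proposition}

\begin{proof}
Normal coordinates at $o$ identify $B$ with a Euclidean ball. We write $D$ for
coordinate derivatives and a dot for the Euclidean pairing. Thus
$\Hess\phi=D^2\phi-\Gamma(x,D\phi)$, where
$\Gamma(x,p)_{ij}=\sum_k\Gamma_{ij}^k(x)p_k$. Let $L\geq1$ be a large parameter
and put
\[
 w(x)=\frac L2(|x|^2-\rho^2).
\]
Constants denoted by $C$ depend only on the metric on $B$ and on $\rho$.
Hessian comparison gives $\Hess w\geq Lg$, so $w$ is admissible for large $L$
by Corollary~\ref{cor:cone}. The form $H=L^{-1}\Hess w$ is independent of $L$
and equals $g$ at $o$. Moreover
\[
 P(\Hess w)=L^n\bigl(\det H+O(L^{-2})\bigr),\qquad |\nabla w|=L|x|.
\]
Rescaling $x$ by $L$ in the integral shows that
\begin{equation}
 I(w)\to1\quad\text{as }L\to\infty.
 \label{eq:mass}
\end{equation}

Let $\cF$ be the set of admissible functions on $B$ which are nonpositive on
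$X$ and equal to $w$ where $|x|\geq2\rho$. It contains $w$. Its members are
geodesically convex. Following the geodesic in the direction of the gradient
until it meets $\{|x|\geq2\rho\}$, we see that their gradients are bounded by
$3\rho L$. We may therefore choose $u_j\in\cF$ converging uniformly to a convex
function $u$ with
\begin{equation}
 \int_Bu\dd\Vol_g=\sup_{\phi\in\cF}\int_B\phi\dd\Vol_g.
 \label{eq:maximal}
\end{equation}
By Lemma~\ref{lem:GB}, $I(u_j)=I(w)$ for every $j$. Let
$X_0=\{x\in X:u(x)=0\}$.

\smallskip
\emph{Passage to the limit.}
The Hessians of $u_j$ may concentrate, so we parametrise the graphs of their
gradients by a Legendre transform, in the manner of Minty \cite{Minty}. Since
$\Hess u_j>0$ and $|Du_j|\leq CL$, there is $0<b\leq CL$ such that
$U_j=u_j+b|x|^2/2$ satisfies $D^2U_j\geq\mathrm{Id}$ for every $j$. Put
$U=u+b|x|^2/2$ and, for $y\in\R^n$,
\[
 v_j(y)=\max_{x\in B}\bigl(x\cdot y-U_j(x)\bigr),\qquad
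 v(y)=\max_{x\in B}\bigl(x\cdot y-U(x)\bigr).
\]
These functions are convex. Their gradients are the respective maximising
points, and are $1$-Lipschitz by the uniform convexity of $U_j$ and $U$. As
$v_j\to v$ uniformly, $Dv_j\to Dv$ uniformly on bounded sets.

The maximum defining $v_j(y)$ is attained at $x\in\partial B$ exactly when
$y=DU_j(x)+tx$ for some $t\geq0$. This condition does not depend on $j$. Hence
the open set $Y=DU_j(\operatorname{int}B)$ does not depend on $j$ either. It
lies in a ball of radius $CL$, and on it $Dv_j$ is the inverse of $DU_j$.

Put $J(x,p)=b\,\mathrm{Id}+\Gamma(x,p)$. For an invertible symmetric matrix $S$
define
\[
 F_t(x,p,S)=\sqrt{\det(g_{ij}(x))}\,\det S\;P_x\bigl(S^{-1}-J(x,p)+tg\bigr).
\]
The last factor is a linear combination of minors of $S^{-1}$. By Jacobi's
identity, each of these multiplied by $\det S$ is, up to sign, a minor of $S$.
Thus $F_t$ is a linear combination of minors of $S$, with coefficients smooth
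in $(x,p,t)$. We use this expression to define it for singular $S$ as well. In
particular
\begin{equation}
 F_t(x,p,0)=\det(g_{ij}(x))^{-1/2}.
 \label{eq:vertical}
\end{equation}
For almost every $y\in Y$ set
\[
 x=Dv(y),\qquad p=y-bx,\qquad S=D^2v(y),\qquad f_t(y)=F_t(x,p,S),
\]
so that $0\leq S\leq\mathrm{Id}$. We regard $p$ as a covector at $x$. Define
$p_j$ and $f_{t,j}$ in the same way from $v_j$. The substitution $y=DU_j(x)$
and Corollary~\ref{cor:cone}(ii) give
\[
 I(w)=\int_Yf_{0,j}\,G(p_j)\dd y,\qquad f_{t,j}\geq f_{0,j}>0\quad(t\geq0).
\]
If uniformly Lipschitz maps converge uniformly, then all minors of their
derivatives converge weakly-$*$ in $L^\infty$; see \cite[Chapter 8]{Dacorogna}.
Hence $f_{t,j}\to f_t$ weakly-$*$ for each $t$. Using first rational $t$ and
then continuity in $t$, we obtain
\begin{equation}
 I(w)=\int_Yf_0\,G(p)\dd y,\qquad
 f_t(y)\geq f_0(y)\geq0\quad\text{for almost every $y$ and all }t\geq0.
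 \label{eq:limit}
\end{equation}
Since $x$ is the maximising point for $v(y)$, we also have
$u(x')\geq u(x)+p\cdot(x'-x)-b|x'-x|^2/2$ on $B$. Differentiating along
geodesics from $x$ and using the convexity of $u$ gives
\begin{equation}
 p\in\partial u(x).
 \label{eq:subgradient}
\end{equation}

\smallskip
\emph{Vanishing away from the contact points.}
We claim that $f_0(y)=0$ for almost every $y$ such that $|x|<2\rho$ and
$x\notin X_0$. Suppose instead that $f_0(y)>0$ at such a point, where $Dv$ is
differentiable and the inequalities in \eqref{eq:limit} hold. For $\eta>0$ let
\[
 A_\eta=(S+\eta\,\mathrm{Id})^{-1}-J(x,p).
\]
Choose $T>0$ with $Tg-J(x,p)\in\cC_x$. By Corollary~\ref{cor:cone}(i),
$P_x(A_\eta+tg)>0$ for all $t\geq T$ and all $\eta>0$. As $\eta\downarrow0$,
the function $F_t(x,p,S+\eta\,\mathrm{Id})$ converges to
$f_t(y)\geq f_0(y)>0$, uniformly for $t\in[0,T]$. We can therefore fix
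$\eta>0$ such that $P_x(A_\eta+tg)>0$ for every $t\geq0$, that is,
$A_\eta\in\cC_x$.

Put $S'=S+\frac\eta2\mathrm{Id}$. For small $k\in\R^n$ we have
$v(y+k)\leq v(y)+x\cdot k+\frac12k\cdot S'k$. Insert this in
$U(x+h)\geq(x+h)\cdot(y+k)-v(y+k)$ and take $k=(S')^{-1}h$. For small $h$ the
result is
\[
 u(x+h)\geq u(x)+p\cdot h
 +\tfrac12h\cdot\bigl((S')^{-1}-b\,\mathrm{Id}\bigr)h.
\]
Consider the quadratic polynomial
\[
 \phi(x+h)=u(x)+p\cdot h
 +\tfrac12h\cdot\bigl((S+\eta\,\mathrm{Id})^{-1}-b\,\mathrm{Id}\bigr)h.
\]
Its Riemannian Hessian at $x$ is $A_\eta$. By Corollary~\ref{cor:cone}(iv)
there are $c,r>0$ such that, on the coordinate ball $B'=\{x+h:|h|\leq r\}$, the
function $\phi$ is admissible and $\phi(x+h)\leq u(x+h)-c|h|^2$. We take $r$ so
small that $B'\subset B_{2\rho}(o)$ and $B'\cap X\subset\{x\}$. Choose
$0<\delta\leq cr^2/16$. If $x\in X$, then $u(x)<0$, and we also require
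$u(x)+2\delta\leq0$.

Let $\chi$ be a smooth even convex function with $\chi(t)=|t|$ for
$|t|\geq\delta$. On $B'$ form the regularised maximum
\[
 \tilde u_j=\tfrac12\bigl(u_j+\phi+\delta+\chi(u_j-\phi-\delta)\bigr),
\]
which lies between $\max(u_j,\phi+\delta)$ and
$\max(u_j,\phi+\delta)+\delta/2$. Its Hessian is a convex combination of
$\Hess u_j$ and $\Hess\phi$ plus a nonnegative form, so it is admissible by
Corollary~\ref{cor:cone}(i). Suppose $j$ is so large that $|u_j-u|\leq\delta$.
Where $r/2\leq|h|\leq r$ we have $\phi+\delta\leq u-3\delta\leq u_j-2\delta$,
so $\tilde u_j=u_j$ there. Also $\tilde u_j(x)\leq u(x)+2\delta$. Extending
$\tilde u_j$ by $u_j$ therefore gives a member of $\cF$. But
$\phi(x)+\delta>u(x)$, and so
\[
 \liminf_{j\to\infty}\int_B\tilde u_j\dd\Vol_g
 \geq\int_Bu\dd\Vol_g+\int_{B'}(\phi+\delta-u)_+\dd\Vol_g>\int_Bu\dd\Vol_g.
\]
This contradicts \eqref{eq:maximal} and proves the claim.

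\smallskip
\emph{The remaining mass.}
If $|x|\geq2\rho$, then $u(x)=w(x)\geq3L\rho^2/2$. On the other hand $u\leq0$
at the points of $X$, which are within distance $4\rho$ of $x$. Thus
\eqref{eq:subgradient} gives $|p|_g\geq3L\rho/8$. Since $|J|\leq CL$ and
$0\leq S\leq\mathrm{Id}$, we have $f_0\leq CL^n$. The measure of $Y$ is at most
$CL^n$. Hence the part of $Y$ where $|x|\geq2\rho$ contributes at most
$CL^{2n}\e^{-9L^2\rho^2/128}$ to the integral in \eqref{eq:limit}.

Finally let $x_0\in X_0$. On the level set $\{Dv=x_0\}$ of the Lipschitz map
$Dv$ we have $S=0$ almost everywhere. By \eqref{eq:vertical}, the translation
$y\mapsto p=y-bx_0$ carries the measure $f_0G(p)\dd y$ on this set to Gaussian
measure on $T^*_{x_0}M$. By \eqref{eq:subgradient} its mass is at most
$\gamma(\partial u(x_0))$. Altogether,
\[
 I(w)\leq\sum_{x_0\in X_0}\gamma(\partial u(x_0))
 +CL^{2n}\e^{-9L^2\rho^2/128}.
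\]
In view of \eqref{eq:mass}, this gives \eqref{eq:concentration} when $L$ is
large.
\end{proof}

We can now prove the angle inequality, together with the uniform improvement
that is needed for the equality case.

\begin{corollary}
\label{cor:angles}
Every nonempty finite set $X\subset M$ satisfies \eqref{eq:angles}.

Moreover, let $K_0$ be a closed geodesic ball in a totally geodesic submanifold
of $M$. Suppose that at each point of $K_0$ some two-plane tangent to $K_0$ has
negative curvature. Then there is $\theta>1$, depending only on $n$, $K_0$ and
$\rho$, such that
\[
 \sum_{x\in X}\gamma(N_x(X))\geq\theta
\]
for every finite $X\subset B_\rho(o)$ with $K_0\subset\conv(X)$.
\end{corollary}

\begin{proof}
Choose a ball $B_\rho(o)$ containing $X$, and take $u_j$ and $u$ from
Proposition~\ref{prop:maximiser}. If $x\in X$ and $u(x)=0$, then
$\partial u(x)\subset N_x(X)$ because $u\leq0$ on $X$. Letting
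$\varepsilon\downarrow0$ in \eqref{eq:concentration} proves \eqref{eq:angles}.

For the second assertion let $K_0$ have centre $z$ and radius $r$, and let
$\Delta$ be its intrinsic Laplacian. As $K_0$ is totally geodesic and compact,
Corollary~\ref{cor:cone}(ii) and (iii) bound $\Delta u_j$ below by a positive
constant depending only on $K_0$. Hence there is $c>0$, also depending only on
$K_0$, such that $u_j-c(\dist(z,\cdot)^2-r^2)$ is subharmonic on $K_0$.
Convexity gives $u_j\leq0$ on $\conv(X)$, so the maximum principle yields
$u(z)\leq-cr^2$.

If $x\in X$, $u(x)=0$ and $p\in\partial u(x)$, it follows that
$|p|\geq cr^2/(2\rho)$. Let $1/\theta<1$ be the Gaussian measure of
$\{|p|\geq cr^2/(2\rho)\}$. Since $N_x(X)$ is a cone,
$\gamma(\partial u(x))\leq\gamma(N_x(X))/\theta$. Now let
$\varepsilon\downarrow0$ again.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

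Let $\varphi\colon\Sigma^k\to M$ be the immersion. We identify $T_x\Sigma$ with
a subspace of $T_{\varphi(x)}M$, and define the cone of supporting normals at
$x$ by
\[
 \cN_x=\{q\perp T_x\Sigma:\langle q,\log_{\varphi(x)}\varphi(x')\rangle\leq0
 \text{ for all }x'\in\Sigma\}.
\]
Taylor's formula in normal coordinates gives, uniformly in $x$,
\begin{equation}
 \log_{\varphi(x)}\varphi(\exp^\Sigma_xv)=v+\tfrac12\II(v,v)+O(|v|^3).
 \label{eq:taylor}
\end{equation}
Hence $A_q\geq0$ for $q\in\cN_x$, and $A_q=0$ if both $q$ and $-q$ lie in
$\cN_x$. Since $\det A_q$ is homogeneous of degree $k$ on a space of dimension
$n-k$, integration in polar coordinates shows that
\begin{equation}
 \tau_+(\Sigma):=\int_\Sigma\int_{\cN_x}\det A_q\;G(q)\dd q\dd x
 \leq\frac{\tau(\Sigma)}{2s_{n-1}}.
 \label{eq:tauplus}
\end{equation}
It remains to compare $\tau_+$ with the exterior angles of finite subsets.

\begin{lemma}
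\label{lem:nets}
There are finite sets $X_\varepsilon\subset\varphi(\Sigma)$, indexed by
$\varepsilon=1,\frac12,\frac13,\ldots$, which converge to $\varphi(\Sigma)$ in
the Hausdorff distance and satisfy
\[
 \limsup_{\varepsilon\to0}\sum_{x\in X_\varepsilon}\gamma(N_x(X_\varepsilon))
 \leq\tau_+(\Sigma).
\]
\end{lemma}

\begin{proof}
Triangulate $\Sigma$ by finitely many smooth embeddings $\psi_i$ of the standard
simplex $T\subset\R^k$. Put
\[
 Z_\varepsilon=\bigcup_i\psi_i(T\cap\varepsilon\Z^k),\qquad
 X_\varepsilon=\varphi(Z_\varepsilon),
\]
and abbreviate $N^\varepsilon_x=N_{\varphi(x)}(X_\varepsilon)$ for
$x\in Z_\varepsilon$. Every point of $\Sigma$ is within intrinsic distance
$C\varepsilon$ of $Z_\varepsilon$, where $C$ now denotes constants independent
of $\varepsilon$.

Write an element of $N^\varepsilon_x$ as $\varepsilon a+q$, with $a$ tangent
and $q$ normal to $\Sigma$. By the density of $Z_\varepsilon$, for small
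$\varepsilon$ it contains a point $\exp^\Sigma_xv$ with $|v|\leq C\varepsilon$
and $\langle a,v\rangle\geq\varepsilon|a|$. Testing against this point and
using \eqref{eq:taylor} gives $|a|\leq C|\varepsilon a+q|$. For small
$\varepsilon$ we conclude that $|a|\leq C|q|$. Thus in
\begin{equation}
 \varepsilon^{-k}\gamma(N^\varepsilon_x)
 =\iint\mathbf 1_{\{\varepsilon a+q\in N^\varepsilon_x\}}
 \,G(\varepsilon a+q)\dd a\dd q
 \label{eq:rescaled}
\end{equation}
the integrand is bounded by the fixed integrable function
$\mathbf 1_{\{|a|\leq C|q|\}}G(q)$.

Fix one of the maps $\psi=\psi_i$. Let $h_\varepsilon$ be the function on
$\R^k$ which equals $\varepsilon^{-k}\gamma(N^\varepsilon_{\psi(z)})$ on the
cube $z+[0,\varepsilon)^k$ for each $z\in T\cap\varepsilon\Z^k$, and vanishes
elsewhere. These functions are uniformly bounded, and their supports shrink to
$T$. The integral of $h_\varepsilon$ is the sum of the angles at the points
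coming from this simplex.

Let $\zeta$ be an interior point of $T$, let $z_\varepsilon$ be the corner of
the cube containing it, and put $x=\psi(\zeta)$. Identify the tangent and
normal spaces near $x$ by smooth orthonormal frames. Suppose that
$\varepsilon a+q\in N^\varepsilon_{\psi(z_\varepsilon)}$ for infinitely many
$\varepsilon$. Passing to the limit gives $q\in\cN_x$. For each $m\in\Z^k$ the
point $\psi(z_\varepsilon+\varepsilon m)$ eventually belongs to
$Z_\varepsilon$. Testing against it, using \eqref{eq:taylor} and dividing by
$\varepsilon^2$, we find that
\begin{equation}
 \langle a,\ell\rangle\leq\tfrac12A_q(\ell,\ell)
 \quad\text{for every $\ell$ in the lattice }\mathrm d\psi_\zeta(\Z^k).
 \label{eq:voronoi}
\end{equation}
If $A_q>0$, this says that $A_q^{-1}a$ lies in the Voronoi cell of the lattice
for the inner product $A_q$. The volume of that cell is the covolume of the
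lattice, which is the Jacobian $\operatorname{Jac}\psi(\zeta)$. The solutions
$a$ of \eqref{eq:voronoi} therefore fill a volume of at most
$\det A_q\operatorname{Jac}\psi(\zeta)$. Adding a small multiple of the metric
to $A_q$ gives the same bound when $A_q$ is only nonnegative. Fatou's lemma for
upper limits, applied to \eqref{eq:rescaled}, now gives
\[
 \limsup_{\varepsilon\to0}h_\varepsilon(\zeta)
 \leq\operatorname{Jac}\psi(\zeta)\int_{\cN_x}\det A_q\;G(q)\dd q.
\]
Apply it again to the integral of $h_\varepsilon$ and sum over the simplices.
Every point of $X_\varepsilon$ is counted at least once, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Corollary~\ref{cor:angles} and Lemma~\ref{lem:nets} give
$\tau_+(\Sigma)\geq1$. Together with \eqref{eq:tauplus}, this proves
\eqref{eq:CL}.

Suppose that equality holds, so that $\tau_+(\Sigma)=1$. Let
$K=\conv(\varphi(\Sigma))$, and fix a ball $B_\rho(o)$ containing it. By
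\cite[Theorem 1.6]{CheegerGromoll}, $K$ is the closure of its relative interior
$K^\circ$, which is a smooth totally geodesic submanifold. We claim that the
curvature of $K^\circ$ vanishes.

If it does not, there are $z\in K^\circ$ and $r>0$ such that
$K\cap\overline B_{2r}(z)$ is a geodesic ball in $K^\circ$ with a negatively
curved tangent plane at each point. Put $K_0=K\cap\overline B_r(z)$ and
$K_\varepsilon=\conv(X_\varepsilon)\subset K$. For small $\varepsilon$ the
closed $r$-neighbourhood of $K_\varepsilon$ contains $\varphi(\Sigma)$. Being
convex, it contains $K$. This forces $K_0\subset K_\varepsilon$. Indeed, if
$x\in K_0\setminus K_\varepsilon$, take the segment to $x$ from its nearest
point in $K_\varepsilon$. It lies in $K$, so it is tangent to $K^\circ$ at $x$
and can be prolonged within $K$ by a length $r$. The new endpoint has distance
greater than $r$ from $K_\varepsilon$, which is impossible. The second part of
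Corollary~\ref{cor:angles} thus applies to $X_\varepsilon$ for all small
$\varepsilon$, with the same $\theta$. Lemma~\ref{lem:nets} then gives
$\tau_+(\Sigma)\geq\theta>1$, a contradiction.

Now let $z\in K^\circ$ and $V=T_zK^\circ$. As $K^\circ$ is convex and has zero
curvature, $\log_z$ maps $K$ isometrically onto a convex subset of $V$. The
submanifold $\exp_z(V)$ is totally geodesic along $K^\circ$, and its metric is
Euclidean there in these coordinates. By continuity its second fundamental form
and its Christoffel symbols vanish on all of $K$. Consequently the Euclidean
immersion
\[
 \log_z\circ\,\varphi\colon\Sigma\to V\subset T_zM\simeq\R^n
\]
has the same induced metric as $\varphi$, and the same second fundamental form
up to an isometry of normal spaces. It therefore has the same value of $\tau$.
By the theorem of Chern and Lashof \cite{ChernLashof}, due to Fenchel when
$k=1$, an immersion of a closed connected $k$-manifold in $\R^n$ has
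$\tau=2s_{n-1}$ if and only if it is an embedding onto a convex hypersurface of
a $(k+1)$-dimensional affine subspace. Hence $\varphi$ embeds $\Sigma$ as the
relative boundary of the flat $(k+1)$-dimensional set $K$. Conversely, if
$\varphi$ is such an embedding, the same identification gives
$\tau(\Sigma)=2s_{n-1}$.

For a convex hypersurface $\tau(\Gamma)=2\int_\Gamma GK$, which gives the last
assertion.
\end{proof}

Corollary~\ref{cor:pinching} follows from Theorem~\ref{thm:main} and
Lemma~\ref{lem:pinching}.

\end{document}
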